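\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumptions}
\numberwithin{equation}{section}

\def\A{\EuScript{A}}
\def\B{\EuScript{B}}
\def\F{\EuScript{F}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\epsilon}
\def\la{\lambda}
\def\loc{\mathrm{loc}}
\def\dist{\mathrm{dist}}

\begin{document}

\title[Measurable rigidity of cocycles with several exponents]
{Measurable rigidity of linear cocycles with several Lyapunov exponents over partially hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study measurable conjugacies between H\"older linear cocycles with any number of Lyapunov exponents over a partially hyperbolic diffeomorphism. Such a conjugacy need not be continuous. We prove that it nevertheless forces the cocycles to have the same irreducible factors up to H\"older conjugacy. If one cocycle is irreducible, then the two are H\"older conjugate. This holds for sufficiently bunched cocycles over accessible center bunched volume-preserving systems with non-zero exponents, and for all cocycles with unstable holonomies over mostly contracting systems. The main technical result states that every measurable invariant subbundle of the top Oseledets space is cut out by a H\"older invariant subbundle. We also show that, over any accessible system, subbundles and conjugacies invariant under holonomies are globally H\"older continuous.
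\end{abstract}

\maketitle

\section{Introduction and main results}

Linear cocycles appear whenever a dynamical system is differentiated, and rigidity arguments often produce a conjugacy between two of them which is only measurable. We ask what such a conjugacy implies when the base is partially hyperbolic.

\begin{definition}
Let $f$ be a homeomorphism of a compact set $\Lambda$. A {\em linear cocycle} $\A$ over $f$ on a vector bundle $\E$ is a continuous family of isomorphisms $\A_x:\E_x\to\E_{fx}$. A {\em conjugacy} between $\A$ and a cocycle $\B$ on $\E'$ is a family of isomorphisms $C(x):\E_x\to\E'_x$ with
$$\B_x\circ C(x)=C(fx)\circ\A_x .$$
For a measurable conjugacy this is required almost everywhere.
\end{definition}

Over accessible center bunched volume-preserving diffeomorphisms, Wilkinson \cite{W} proved that a measurable conjugacy between scalar H\"older cocycles is H\"older. Kalinin and Sadovskaya obtained continuity for fiber bunched cocycles when one of them is uniformly quasiconformal \cite{KS16}. In \cite{KS23}, which is our starting point, they treated a class of block-triangular cocycles and perturbations of constant cocycles. For hyperbolic systems see \cite{S15,Bu,KSW,DW,KS26}. In these results on measurable conjugacies the cocycles have one Lyapunov exponent, or split continuously into such cocycles. A generic fiber bunched cocycle of rank at least two has more than one exponent \cite{ASV}.

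With several exponents there are two obstacles. First, multiplying the Oseledets spaces by distinct constants gives a measurable conjugacy of a cocycle with itself, which is discontinuous whenever the Oseledets splitting is. So one should ask for {\em some} continuous conjugacy. Second, even this may not exist. Pollicott and Walkden \cite{PW} found cocycles
\begin{equation}\label{PW}
\begin{pmatrix} a(x)&b(x)\\0&1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix} a(x)&0\\0&1\end{pmatrix}
\end{equation}
close to the identity which are conjugate measurably but not continuously. These cocycles are reducible and have the same diagonal blocks. We show that this is a general phenomenon: the irreducible diagonal blocks are always determined.

\begin{assumption}\label{ass}
The map $f$ is a $C^2$ partially hyperbolic diffeomorphism of a compact connected manifold $\M$, $\mu$ is an invariant probability measure with support $\Lambda$, and one of the following holds.
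\begin{itemize}
\item[(I)] $f$ is accessible and center bunched, and $\mu$ is a volume with no zero Lyapunov exponents.
\item[(II)] $\mu$ is ergodic, its conditional measures on strong unstable leaves are absolutely continuous, and its center exponents are negative. The orbit of each strong unstable leaf in $\Lambda$ is dense in $\Lambda$.
\end{itemize}
\end{assumption}

For one-dimensional center, (I) holds on a $C^1$ open and dense set of volume-preserving partially hyperbolic diffeomorphisms \cite{HHU,BB}. Condition (II) holds for each physical measure of a diffeomorphism with mostly contracting center \cite{BV,DVY}, in particular of a transitive Anosov diffeomorphism.

All cocycles are defined over $\Lambda$. By {\em holonomies} we mean the stable and unstable ones in case (I), and only the unstable ones in case (II), see Section \ref{hol}. An {\em H-subbundle} is a H\"older subbundle invariant under the cocycle and its holonomies. An {\em H-conjugacy} is a H\"older conjugacy which intertwines the holonomies. A cocycle is {\em irreducible} if its only H-subbundles are $0$ and $\E$.

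We write $\la_+(\A)$ and $\la_-(\A)$ for the extreme exponents of $\A$ with respect to $\mu$, and $E^+$ for the Oseledets space of $\la_+(\A)$. We fix $\chi>0$ such that $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$ are at most $e^{-\chi}$.

\begin{theorem}\label{irr}
Suppose that either
\begin{itemize}
\item[(i)] {\em (I)} holds, $\A$ and $\B$ are $\beta$-H\"older fiber bunched cocycles of rank $d$, and $2d\,(\la_+(\A)-\la_-(\A))\le\beta\chi$, or
\item[(ii)] {\em (II)} holds, and $\A$ and $\B$ are H\"older cocycles with unstable holonomies.
\end{itemize}
If $\A$ is irreducible and $C$ is a $\mu$-measurable conjugacy between $\A$ and $\B$, then there is an H-conjugacy between $\A$ and $\B$ which agrees with $C$ on $E^+$ almost everywhere.
\end{theorem}

In general, a maximal flag of H-subbundles has irreducible successive quotients. We call them the {\em factors} of the cocycle. They are well defined up to order and H-conjugacy, see Section \ref{JH}.

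\begin{theorem}\label{fac}
Suppose that either
\begin{itemize}
\item[(i)] {\em (I)} holds, and $\A$ and $\B$ are $\beta$-H\"older cocycles of rank $d$ which both satisfy, for some $K$ and for $\e=\e(f,\beta,d)>0$,
\begin{equation}\label{conf}
\|\A^n_x\|\cdot\|(\A^n_x)^{-1}\|\le Ke^{\e|n|}\quad\text{for all }x\in\M,\ n\in\Z,\quad\text{or}
\end{equation}
\item[(ii)] {\em (II)} holds, and $\A$ and $\B$ are H\"older cocycles with unstable holonomies.
\end{itemize}
If $\A$ and $\B$ are $\mu$-measurably conjugate, then they have the same factors, counted with multiplicity, up to H-conjugacy. In particular, they have the same Lyapunov exponents for every invariant measure on $\Lambda$ and the same eigenvalues at every periodic point of $\Lambda$.
\end{theorem}

Example \eqref{PW} shows that one cannot recover more than the factors in general. For a constant cocycle one can. The next statement is an analog of \cite[Theorem 1.5]{KS23} in which $\B$ need not be close to $\A$.

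\begin{corollary}\label{const}
Assume {\em (II)}. Any $\mu$-measurable conjugacy between a constant cocycle $\A$ and a H\"older cocycle $\B$ with unstable holonomies coincides almost everywhere with a H\"older conjugacy.
\end{corollary}

These results follow from our main technical theorem. Cocycles of class $\beta$ are defined in Section \ref{hol}. They include direct sums of $\beta$-H\"older fiber bunched cocycles.

\begin{theorem}\label{top}
Let $\A$ be a H\"older cocycle with holonomies. Assume either {\em (II)}, or that {\em (I)} holds and $\A$ has class $\beta$ and rank $D$ with $D(\la_+(\A)-\la_-(\A))\le\beta\chi$. Then for every $\mu$-measurable invariant subbundle $U\subset E^+$ there is an H-subbundle $Z$ such that $Z\cap E^+=U$ almost everywhere.
\end{theorem}

Thus an irreducible cocycle is determined by its restriction to the top Oseledets space, much as an irreducible representation is determined by its highest weight.

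The difficulty is that $U$ is regular only along unstable manifolds. Let $E^-$ be the sum of the other Oseledets spaces. The larger subbundle $S=U\oplus E^-$ is regular along stable manifolds. We use the inclusion $U\subset S$ at heteroclinic points to construct $Z$ between $U$ and $S$. The regularity of $U$ and $S$ comes from Ledrappier's invariance principle \cite{L} and from holonomies along Pesin manifolds, as in Viana \cite{V}. Stronger bunching was used to control spans of transported vectors by Bochi and Garibaldi \cite{BG}.

To apply Theorem \ref{top} to quotients we need them to be H\"older. In \cite{KS23} it is noted that global H\"older continuity of invariant objects is not known to follow from accessibility. We prove that it does. The argument adapts Wilkinson's idea for scalar cocycles \cite{W}, and uses neither an invariant measure nor center bunching.

\begin{theorem}\label{holder}
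Let $f$ be an accessible $C^2$ partially hyperbolic diffeomorphism and let $\A$ be a H\"older cocycle with stable and unstable holonomies. Then any field of subspaces invariant under both holonomies is H\"older continuous. Its exponent depends only on $f$ and on the H\"older exponents of the bundle, the cocycle and the holonomies. Any conjugacy between two such cocycles which intertwines both holonomies is H\"older continuous.
\end{theorem}

In particular, the conjugacies obtained in \cite{KS23} are globally H\"older when the cocycles are.

Our other results have two limitations. They do not cover zero center exponents, which are allowed in \cite{KS23}. Also, in case (I) they require the exponents of the cocycle to be closer together than fiber bunching guarantees. We do not know whether these restrictions are necessary.

Section \ref{prelim} contains the definitions and background. Theorem \ref{holder} is proved in Section \ref{holder sec}, and Theorem \ref{top} in Section \ref{top sec}. The remaining results are deduced in Section \ref{last}.

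\section{Preliminaries}\label{prelim}

\subsection{Partially hyperbolic diffeomorphisms}
A diffeomorphism $f$ is {\em partially hyperbolic} if $T\M=E^s\oplus E^c\oplus E^u$ is a $Df$-invariant splitting and, for some Riemannian metric and continuous functions $\nu<1<\hat\nu$, $\gamma$, $\hat\gamma$, unit vectors in the three subbundles satisfy
$$\|Df\,v^s\|<\nu<\gamma<\|Df\,v^c\|<\hat\gamma<\hat\nu<\|Df\,v^u\|.$$
It is {\em center bunched} if $\hat\gamma/\gamma<\min\{\nu^{-1},\hat\nu\}$. We allow $E^c=0$, and in case (II) also $E^s=0$.

The strong foliations are denoted by $W^s$ and $W^u$, and $W^{s/u}_\loc(x)$ are the closed unit balls in their leaves. Their holonomy maps between $C^1$ transversals are H\"older \cite{PSW}. An {\em su-path} is a finite sequence of points, each lying on a local stable or unstable leaf of the preceding one. We call $f$ {\em accessible} if such paths join any two points.

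\subsection{H\"older bundles, cocycles and holonomies}\label{hol}
The word H\"older refers to some positive exponent unless one is specified. We realize each H\"older bundle $\E$ as a subbundle of $\Lambda\times\R^N$, with the induced inner product and with orthogonal projections $\Pi_x:\R^N\to\E_x$. Quotients are realized as orthogonal complements. A cocycle is $\beta$-H\"older if the matrices $\Pi_x$ and $A(x)=\A_x\Pi_x$ are $\beta$-H\"older in $x$. We write $\A^n_x:\E_x\to\E_{f^nx}$, $n\in\Z$, for the iterates, and
$$A^n(x)=A(f^{n-1}x)\cdots A(x),\qquad A^0=\mathrm{Id}.$$
The letters $K$ and $c$ denote positive constants which may change from line to line.

\begin{definition}
{\em Stable holonomies} for $\A$ are isomorphisms $H^s_{x,y}:\E_x\to\E_y$, defined for $y\in W^s(x)$, such that
\begin{itemize}
\item[(H1)] $H^s_{y,z}H^s_{x,y}=H^s_{x,z}$;
\item[(H2)] $\A_yH^s_{x,y}=H^s_{fx,fy}\A_x$;
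\item[(H3)] $(x,y)\mapsto H^s_{x,y}\Pi_x$ is H\"older on the set of pairs with $y\in W^s_\loc(x)$.
\end{itemize}
Unstable holonomies are defined in the same way. A cocycle with both holonomies has {\em class $\beta$} if it is $\beta$-H\"older and $|H^{s/u}_{x,y}v-v|\le K\,d(x,y)^\beta|v|$ on local leaves.
\end{definition}

By (H2), property (H3) holds on leaves of any bounded size. We will use the following elementary fact.

\smallskip
\noindent$(*)$ If $\|g_n-g\|_{C^0}\le K\theta^n$ with $\theta<1$, and $g_n$ has $\beta$-H\"older constant at most $KL^n$, then $g$ is H\"older with an exponent depending only on $\beta,\theta,L$.
\smallskip

A $\beta$-H\"older cocycle is {\em fiber bunched} if $\|\A^n_x\|\,\|(\A^n_x)^{-1}\|\,\prod_{i=0}^{n-1}\nu(f^ix)^\beta$ tends to $0$ uniformly at an exponential rate, and the same holds for $f^{-1}$ with $\hat\nu^{-1}$ in place of $\nu$. Then
\begin{equation}\label{lim}
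H^s_{x,y}=\lim_{n\to\infty}(\A^n_y)^{-1}\,\Pi_{f^ny}\,\A^n_x
\end{equation}
converges exponentially, uniformly on local leaves, and similarly for $H^u$ \cite{ASV,KS13,S15}. These maps satisfy (H1), (H2) and the estimate defining class $\beta$. Property (H3) follows from $(*)$. The condition for $f^{-1}$ alone gives unstable holonomies.

\begin{lemma}\label{unif}
Let $\A$ be $\beta$-H\"older and satisfy \eqref{conf} with $\e\le\beta\chi/4$. Then the holonomies of $|\det\A|^{-1/d}\A$ are H\"older with an exponent depending only on $f$ and $\beta$.
\end{lemma}

\begin{proof}
The $n$th iterate of the normalized cocycle has norm at most $Ke^{\e|n|}$. Hence consecutive terms in \eqref{lim} differ by at most $Ke^{(2\e-\beta\chi)n}$. By telescoping, the $n$th term has $\beta$-H\"older constant at most $Kne^{2\e n}\mathrm{Lip}(f)^{\beta n}$. Now apply $(*)$.
\end{proof}

\subsection{H-subbundles and factors}\label{JH}
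In case (II) the density of orbits of leaves means that
\begin{equation}\label{min}
\begin{gathered}
\text{a non-empty invariant open subset of $\Lambda$}\\
\text{which is a union of unstable leaves equals $\Lambda$.}
\end{gathered}
\end{equation}

A H\"older bundle map which commutes with the cocycles and their holonomies has constant rank. This follows from accessibility in case (I). In case (II) we apply \eqref{min} to the set where the rank is maximal. Therefore kernels and images of such maps are H-subbundles, and so are sums and intersections of H-subbundles. Subbundles and quotients inherit the holonomies. The usual proof of the Jordan--H\"older theorem now shows that the factors are well defined.

The measure $\mu$ is ergodic, in case (I) by \cite{BW}. Hence the same theorem holds for measurable invariant subbundles and measurable conjugacies. A measurable conjugacy preserves Lyapunov exponents and Oseledets spaces, see \cite[Lemma 4.4]{KSW}.

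\subsection{Pesin manifolds}
We refer to \cite{BP,LY} for the following facts. Let $\W^+$ and $\W^-$ be the Pesin unstable and stable manifolds of $\mu$. In both cases $\mu$ is hyperbolic, and its conditional measures on $\W^+$ are equivalent to the leaf volume. In case (II) we have $\W^+=W^u$.

There is a measurable partition $\xi$ {\em subordinate} to $\W^+$: for almost every $x$ the element $\xi(x)$ is a bounded neighborhood of $x$ in $\W^+(x)$,
$$f^{-1}\xi(x)\subset\xi(f^{-1}x),\qquad \bigcup_{n\ge0}f^n\xi(f^{-n}x)=\W^+(x),$$
and the partitions $f^{-n}\xi$ refine to the partition into points. Such partitions also exist for $W^u$, with elements contained in local leaves \cite{Y}. Reversing time gives them for $\W^-$ and $W^s$.

\begin{lemma}\label{fub}
Let $G$ be an invariant set of full measure. For $\mu\times\mu$ almost every $(x,w)$, every point of transverse intersection of $\W^+(x)$ and $\W^-(w)$ lies in $G$.
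\end{lemma}

\begin{proof}
For almost every $x$ the set $B=\W^+(x)\setminus G$ has zero leaf volume. Fix such an $x$. If $\W^-(w)$ crosses $\W^+(x)$ transversally at a point of $B$, then for some $n\ge0$ the local manifold $\W^-_\loc(f^nw)$ crosses $f^n\W^+(x)$ transversally at a point of $f^nB$. By absolute continuity of the stable lamination, for each $n$ these points $w$ form a set of zero volume in each unstable manifold, and hence a $\mu$-null set. The claim follows from Fubini's theorem.
\end{proof}

\section{H\"older continuity of holonomy invariant subbundles}\label{holder sec}

In this section we prove Theorem \ref{holder}. Let $Z$ be invariant under both holonomies. Its dimension is constant by accessibility. We identify a subspace $V\subset\R^N$ with the orthogonal projection $P(V)$ onto it, and use the Euclidean norm on matrices. For an su-path $\gamma$ let $H_\gamma$ be the composition of the holonomies along it.

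For each $n$ there is $\theta>0$ with the following property. A path $\gamma$ with $n$ legs starting at $x$ can be followed from any nearby point $x'$ by a path $\gamma'$, with legs of length at most 2, such that the endpoints of the two paths, and the matrices $H_\gamma\Pi_x$ and $H_{\gamma'}\Pi_{x'}$, are within $K\,d(x,x')^\theta$ of each other. This follows from (H3) and H\"older continuity of the foliations.

Fix $x_0\in\M$. The set $\Gamma_n$ of paths with $n$ legs starting at $x_0$ is compact. By accessibility and Baire's theorem, for some $n$ its set of endpoints has interior. Every point can be joined to this interior by a path, and the same number of legs serves for nearby points. So we may increase $n$ and assume that $\Gamma_n$ reaches all of $\M$. This $n$ depends only on $f$.

The map $(H,V)\mapsto P(HV)$ is smooth in an injective linear map $H:\E_{x_0}\to\R^N$ and a subspace $V\subset\E_{x_0}$. Put
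$$\Delta(H)=P(HV_1)-P(HV_0)\quad\text{for subspaces }V_0,V_1\subset\E_{x_0}\text{ of dimension }\dim Z.$$
For close $H,H'$ in the compact set $\{H_\gamma:\gamma\in\Gamma_n\}$ we have, uniformly in $V_0,V_1$,
$$|\Delta(H)|\ge c\,\dist(V_0,V_1),\qquad |\Delta(H)-\Delta(H')|\le K\|H-H'\|\,\dist(V_0,V_1).$$
Cover $\Gamma_n$ by finitely many small closed sets. The endpoints of one of them, $\Gamma$, contain a ball $B$. If the sets are small enough and $\gamma_0\in\Gamma$ is fixed, then
\begin{equation}\label{quarter}
|\Delta(H_\gamma)-\Delta(H_{\gamma_0})|\le\tfrac14|\Delta(H_{\gamma_0})|\quad\text{for all }\gamma\in\Gamma\text{ and all }V_0,V_1.
\end{equation}

Now let $x_1$ be at a small distance $r$ from $x_0$. Take $V_0=Z(x_0)$ and $V_1=\Pi_{x_0}Z(x_1)$, and put $v=\Delta(H_{\gamma_0})$. Given $x\in B$, choose $\gamma\in\Gamma$ ending at $x$ and follow it from $x_1$. We reach a point $x'$ with $d(x,x')\le K_1r^\theta$. By invariance, $Z(x)=H_\gamma V_0$, and $Z(x')$ is within $K_1r^\theta$ of $H_\gamma V_1$. Hence \eqref{quarter} gives
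$$|P(Z(x'))-P(Z(x))-v|\le\tfrac14|v|+K_1r^\theta .$$
Suppose that $|v|\ge4K_1r^\theta$. Then passing from $x$ to $x'$ increases the bounded function $\langle P(Z(\cdot)),v/|v|\rangle$ by at least $|v|/2$. Starting at the center of $B$ we can repeat this at least $cr^{-\theta}$ times before leaving $B$. So in any case $|v|\le Kr^\theta$, and therefore $\dist(Z(x_0),Z(x_1))\le Kr^\theta$.

For any two close points $x,x'$, take a path with $n$ legs from $x$ to $x_0$ and follow it from $x'$. The estimate at $x_0$ then gives $\dist(Z(x),Z(x'))\le K\,d(x,x')^{\theta^2}$.

Finally, the graph of a conjugacy which intertwines the holonomies is a holonomy invariant field in $\E\oplus\E'$. So it is a H\"older subbundle. It is transverse to $\E'$ at every point, and hence the conjugacy is H\"older. \qed

\section{Proof of Theorem \ref{top}}\label{top sec}

\subsection{The top Oseledets space along unstable manifolds}
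In this subsection $\A$ is any $\beta$-H\"older cocycle and $\la=\la_+(\A)$. We use only that $\mu$ is ergodic and has a positive exponent, so the results also apply to cocycles over $f^{-1}$.

\begin{proposition}\label{T}
For almost every $x$ and every $y\in\W^+(x)\cap\Lambda$ there is an injective linear map $T_{x,y}:E^+(x)\to\E_y$ with the following properties.
\begin{itemize}
\item[(T1)] $T_{x,y}v$ is the only vector $v'\in\E_y$ such that
$$\limsup_{n\to\infty}\,n^{-1}\log|\A^{-n}_yv'-\A^{-n}_xv|<-\la .$$
\item[(T2)] $T_{x,y}$ is locally H\"older in $y$. For $y\in\W^+_\loc(x)$ we have $|T_{x,y}v-v|\le K(x)\,d(x,y)^\beta|v|$, where $K(x)$ is measurable.
\item[(T3)] If $U\subset E^+$ is a measurable invariant subbundle, then there is an invariant set $G$ of full measure such that $T_{x,y}U(x)=U(y)$ for all $x,y\in G$ with $y\in\W^+(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to construct $T_{x,y}$ for $y\in\W^+_\loc(x)$ and then to iterate. There is $\tau>0$ such that
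$$d(f^{-j}x,f^{-j}y)\le K(x)e^{-\tau j}d(x,y)\quad\text{for }j\ge0.$$
Take any $0<\e<\beta\tau/4$. Following Kalinin \cite{K}, we estimate the cocycle along the orbit of $y$ in the Lyapunov norms along the orbit of $x$:
$$|u|_j=\sum_{i\ge0}e^{-(\la+\e)i}\,|A^i(f^{-j}x)u|,\qquad u\in\R^N .$$
For almost every $x$ we have $|u|\le|u|_j\le K(x)e^{\e j}|u|$, and $A(f^{-j}x)$ has norm at most $e^{\la+\e}$ from $|\cdot|_j$ to $|\cdot|_{j-1}$. Hence the corresponding norm of $A(f^{-j}y)$ is at most $e^{\la+\e}\bigl(1+K(x)e^{(\e-\beta\tau)j}\bigr)$. The product of the correction factors converges, and so
\begin{equation}\label{growth}
\|A^{k-n}(f^{-k}y)\|\le K(x)\,e^{\la(k-n)+2\e k}\quad\text{for }0\le n\le k.
\end{equation}

For a unit vector $v\in E^+(x)$ and $k\ge n$ put $v_{n,k}=A^{k-n}(f^{-k}y)\,\A^{-k}_xv$. Then
$$v_{n,k+1}-v_{n,k}=A^{k-n}(f^{-k}y)\,\bigl[A(f^{-k-1}y)-A(f^{-k-1}x)\bigr]\,\A^{-k-1}_xv .$$
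Since $|\A^{-k}_xv|\le K(x)e^{-(\la-\e)k}$, we obtain
$$|v_{n,k+1}-v_{n,k}|\le K(x)\,e^{-\la n}\,e^{-(\beta\tau-3\e)k}\,d(x,y)^\beta .$$
We define $T_{x,y}v=\lim_kv_{0,k}$. The case $n=0$, together with $(*)$, gives (T2). For general $n$ we have $v_{n,n}=\A^{-n}_xv$ and $\lim_kv_{n,k}=\A^{-n}_yT_{x,y}v$, which gives the inequality in (T1).

Since $\e$ is arbitrary, \eqref{growth} shows that no non-zero vector in $\E_y$ decays under $\A^{-n}$ at a rate faster than $e^{-\la n}$. This gives uniqueness in (T1). Injectivity follows because $\A^{-n}_xv$ decays exactly at this rate. It also follows from (T1) that the maps $T$ commute with $\A$. Moreover, if $y$ is Oseledets regular too, then $T_{x,y}E^+(x)=E^+(y)$ and $T_{y,z}T_{x,y}=T_{x,z}$.

To prove (T3) we use the following theorem of Ledrappier \cite{L}, in the form stated in \cite{AV}.

\smallskip
{\em Let $g$ be an automorphism of a Lebesgue probability space, and let $\mathcal B_0$ be a $\sigma$-algebra such that $g^{-1}\mathcal B_0\subset\mathcal B_0$ and the iterates of $\mathcal B_0$ generate. Let $B$ be a $\mathcal B_0$-measurable matrix cocycle over $g$ with $\log\|B^{\pm1}\|$ integrable and with all exponents equal. Then any invariant probability on the projective bundle which projects to the given measure has $\mathcal B_0$-measurable disintegration.}
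\smallskip

Let $\xi$ be subordinate to $\W^+$. Let $V(x)$ be the space of sections $y\mapsto T_{x,y}v$ over $\xi(x)\cap\Lambda$, where $v\in E^+(x)$, with the supremum norm. This normed space depends only on $\xi(x)$. So does the isomorphism
$$R_x:V(f^{-1}x)\to V(x),\qquad \sigma\mapsto\A\circ\sigma\circ f^{-1},$$
and $\|R_x\|\le\max\|\A\|$ because $f^{-1}\xi(x)\subset\xi(f^{-1}x)$. Choose measurable bases of $V(x)$, constant on the elements of $\xi$, in which the norm is uniformly equivalent to the Euclidean one.

Evaluation of sections gives a measurable conjugacy between $R$ and $\A|_{E^+}$. So $\log|\det R|$ is bounded above and differs from a bounded function by a measurable coboundary. By the ergodic and recurrence theorems it is integrable. Hence $\log\|R^{\pm1}\|$ are integrable, and all exponents of $R$ equal $\la$.

We apply Ledrappier's theorem with $g=f^{-1}$, the $\sigma$-algebra of $\xi$, the cocycle $\wedge^{\dim U}R^{-1}$, and the measure carried by the line $\wedge^{\dim U}U$. It shows that, on a set of full measure, $T_{x,y}U(x)=U(y)$ whenever $y\in\xi(x)$. We intersect all iterates of this set and obtain (T3), since $f^{-n}y\in\xi(f^{-n}x)$ for large $n$.
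\end{proof}

We now fix $U\subset E^+$ as in Theorem \ref{top}. We may assume that $U\ne0$. Put
$$S=U\oplus E^-\quad\text{and}\quad L=S^\perp\subset\E .$$
The adjoint maps $\A_x^*:\E_{fx}\to\E_x$ form a H\"older cocycle over $f^{-1}$. Its top Oseledets space is $(E^-)^\perp$, and $L$ is an invariant subbundle of this space. Proposition \ref{T} gives maps $T^*_{w,y}$, for $y\in\W^-(w)\cap\Lambda$, which preserve $L$. We fix an invariant set $G$ of full measure on which $U\perp L$ and (T3) holds for both $U$ and $L$.

Since $S\cap E^+=U$, it suffices to find an H-subbundle $Z$ with
\begin{equation}\label{sand}
U\subset Z\quad\text{and}\quad Z\perp L\qquad\text{almost everywhere.}
\end{equation}

\subsection{Proof in case (I)}
We enlarge $U$ step by step, keeping a quantitative form of orthogonality to $L$.

\begin{definition}
A measurable subbundle $V$ is {\em $\alpha$-orthogonal} to $L$ if there are sets $P$ of measure arbitrarily close to $1$ and constants $K_P$ such that
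\begin{equation}\label{orth}
|\langle v,\ell\rangle|\le K_P\,d(y,w)^\alpha\,|v|\,|\ell|\quad\text{for all }y,w\in P,\ v\in V(y),\ \ell\in L(w).
\end{equation}
\end{definition}

The next lemma is the step which requires non-zero exponents of $f$.

\begin{lemma}\label{start}
$U$ is $\beta$-orthogonal to $L$.
\end{lemma}

\begin{proof}
Let $P\subset G$ be a compact subset of a Pesin block on which $U$ and $L$ are continuous and the functions $K(x)$ in (T2), for $T$ and $T^*$, are bounded. We may assume that $P$ is the support of $\mu|_P$.

For close $y,w\in P$ the manifolds $\W^+_\loc(y)$ and $\W^-_\loc(w)$ meet transversally at a point $z$ with $d(y,z)+d(w,z)\le K\,d(y,w)$. By Lemma \ref{fub}, $z\in G$ for almost every such pair. Then $T_{y,z}v\in U(z)$ is orthogonal to $T^*_{w,z}\ell\in L(z)$, and (T2) gives \eqref{orth} with $\alpha=\beta$. By continuity it holds for all close pairs in $P$. For the remaining pairs it is trivial.
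\end{proof}

We call a measurable subbundle {\em essentially $s$-invariant} if it is preserved by $H^s$ between points of some set of full measure, and similarly for $u$. Put $\kappa=(\la_+(\A)-\la_-(\A))/\chi$.

\begin{lemma}\label{step}
Let $V$ be a measurable invariant subbundle which is $\alpha$-orthogonal to $L$, where $\kappa<\alpha\le\beta$. Then $V$ is contained in a measurable invariant subbundle $V^s$ which is essentially $s$-invariant and is $\alpha'$-orthogonal to $L$ for every $0<\alpha'<\alpha-\kappa$. The same holds with $u$ in place of $s$.
\end{lemma}

\begin{proof}
Let $\xi$ be a partition subordinate to $W^s$, with conditional measures $\mu_x$. The partitions $\xi_n=f^n\xi$ refine to the partition into points, and $\xi_n(y)$ lies within $e^{-\chi n}$ of $y$.

Let $V^s(x)$ be the smallest subspace of $\E_x$ which contains $H^s_{x',x}V(x')$ for $\mu_x$ almost every $x'$. Thus $V^s$ is the smallest measurable field which contains $V$ and is preserved by $H^s$ within the elements of $\xi$. The image of $V^s$ under $\A$ is the smallest such field for the finer partition $\xi_1$. So this image is contained in $V^s$, and equals it almost everywhere since $f$ preserves $\mu$. Hence $V^s$ is invariant. It follows that $V^s$ is preserved by $H^s$ within the elements of each $f^{-n}\xi$, so it is essentially $s$-invariant.

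A non-zero linear functional on $V^s(x)$ cannot vanish on $H^s_{x',x}V(x')$ for $\mu_x$ almost every $x'$. By compactness of the unit sphere, there are $c_0>0$ and a set $Q$ of positive measure such that for each $x\in Q$ and each functional $\eta$ on $V^s(x)$
\begin{equation}\label{span}
\mu_x\bigl\{x':\ \|\eta\circ H^s_{x',x}|_{V(x')}\|\ge c_0\|\eta\|\bigr\}\ge c_0 .
\end{equation}

Let $P$ be as in \eqref{orth}, and let $y$ be a typical point of $P$. By the martingale convergence theorem, the conditional measure of $P$ in $\xi_n(y)$ exceeds $1-c_0$ for all large $n$. For small $\delta>0$ let $n$ be the least integer with $e^{-\chi n}\le\delta$ and $x=f^{-n}y\in Q$. By the ergodic theorem, $n=(1+o(1))\,\chi^{-1}|\log\delta|$ as $\delta\to0$.

Let $w\in P$ with $d(y,w)\le\delta$, let $\ell\in L(w)$ be a unit vector, and put $\eta=\langle\A^n_x\,\cdot\,,\ell\rangle$ on $V^s(x)$. By \eqref{span} we can choose $x'\in\xi(x)$ and a unit vector $v\in V(x')$ such that
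$$y'=f^nx'\in P\quad\text{and}\quad|\eta(H^s_{x',x}v)|\ge c_0\|\eta\|.$$
The vector $v'=\A^n_{x'}v$ lies in $V(y')$ and satisfies $H^s_{y',y}v'=\A^n_xH^s_{x',x}v$. In particular, $|v'|\le K\|\A^n_x\|$. Since $d(y',y)\le\delta$ and $d(y',w)\le2\delta$, we get
$$c_0\|\eta\|\le|\langle H^s_{y',y}v',\ell\rangle|\le|\langle v',\ell\rangle|+K\delta^\beta|v'|\le K\delta^\alpha\|\A^n_x\| .$$
Therefore every unit vector $u\in V^s(y)$ satisfies
$$|\langle u,\ell\rangle|\le\|\eta\|\,\|(\A^n_x)^{-1}\|\le K\delta^\alpha\,\|\A^{-n}_y\|\,\|(\A^{-n}_y)^{-1}\|=\delta^{\,\alpha-\kappa+o(1)}.$$
The term $o(1)$ depends on $y$ but not on $w$, $\ell$ or $u$. So \eqref{orth} holds for $V^s$ and $\alpha'$ with a constant depending on $y$. It remains to remove from $P$ a set of small measure where this constant is large. The proof for $u$ is the same with time reversed.
\end{proof}

We start with $V=U$ and apply Lemma \ref{step} whenever $V$ fails to be essentially $s$-invariant or essentially $u$-invariant. Each application increases the dimension, so there are at most $D-1$ of them. Since $(D-1)\kappa<\beta$, we can keep the exponent positive throughout. We obtain an invariant subbundle $Z\supset U$ which is essentially $s$- and $u$-invariant and is $\alpha$-orthogonal to $L$ for some $\alpha>0$. Taking $w=y$ in \eqref{orth} gives $Z\perp L$ almost everywhere.

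Now we use \cite[Theorem D]{ASV} for the Grassmann bundle of $\E$. For an accessible center bunched volume-preserving $C^2$ diffeomorphism, it states that a measurable section which is essentially invariant under the stable and the unstable holonomies agrees almost everywhere with a continuous section invariant under both. By continuity this section is also $\A$-invariant, and by Theorem \ref{holder} it is H\"older. This proves \eqref{sand}. \qed

\subsection{Proof in case (II)}
Here $\W^+=W^u$. By (H2), (H3) and (T1), we have $T_{x,y}=H^u_{x,y}$ on $E^+(x)$. The manifolds $\W^-$ have dimension complementary to that of $W^u$. Their tangent vectors are contracted by forward iterates, so all their intersections with $W^u$ are transverse.

Fix $w\in G$. Let $\Omega=\Lambda\cap\bigcup_{n\in\Z}\W^-(f^nw)$ and put
$$\tilde L(y)=T^*_{f^nw,\,y}\,L(f^nw)\quad\text{for }y\in\Lambda\cap\W^-(f^nw).$$
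By (T1) and (T3), this field on $\Omega$ is well defined, is invariant under the adjoint cocycle, and equals $L$ on $\Omega\cap G$. For {\em every} $x\in\Lambda$ we define
$$Z_w(x)=\bigl\{v\in\E_x:\ H^u_{x,y}v\perp\tilde L(y)\ \text{ for all }y\in W^u(x)\cap\Omega\bigr\}.$$

\begin{lemma}
$Z_w$ is an H-subbundle.
\end{lemma}

\begin{proof}
By construction, $Z_w$ is invariant under $\A$ and $H^u$. Let $k$ be its minimal dimension, attained at a point $x_0$. The space $Z_w(x_0)$ is given by finitely many independent equations
$$\bigl\langle H^u_{x_0,y_i}v,\ T^*_{w_i,y_i}\ell_i\bigr\rangle=0,$$
where $w_i$ lies on the orbit of $w$, $\ell_i\in L(w_i)$, and $y_i\in W^u(x_0)\cap\W^-(w_i)$.

By transversality, for $x\in\Lambda$ near $x_0$ there is a point $y_i(x)\in W^u(x)\cap\W^-(w_i)$ near $y_i$, and it is H\"older in $x$. Replace $x_0$ and $y_i$ by $x$ and $y_i(x)$ in the equations. By (H3) and (T2), their coefficients are H\"older in $x$. So near $x_0$ they remain independent and define a H\"older subbundle of dimension $k$. This subbundle contains $Z_w$, and equals it by minimality of $k$.

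Thus the set where $\dim Z_w=k$ is open in $\Lambda$, and $Z_w$ is locally H\"older on it. This set is invariant and consists of unstable leaves. By \eqref{min} it equals $\Lambda$.
\end{proof}

By Lemma \ref{fub}, almost every $w$ has the following property: for almost every $x\in G$, all points $y\in W^u(x)\cap\Omega$ lie in $G$. For these points,
$$H^u_{x,y}U(x)=U(y)\perp L(y)=\tilde L(y).$$
Hence $U\subset Z_w$ almost everywhere, for almost every $w$.

Let $Z$ be an H-subbundle of the smallest dimension which contains $U$ almost everywhere. Intersections of H-subbundles are H-subbundles, so $Z\subset Z_w$ for almost every $w$. Taking $x=y=w$ in the definition of $Z_w$ gives $Z(w)\perp L(w)$. This proves \eqref{sand} and completes the proof of Theorem \ref{top}. \qed

\section{Proofs of Theorems \ref{irr} and \ref{fac} and Corollary \ref{const}}\label{last}

\subsection{Proof of Theorem \ref{irr}}
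The cocycles $\A$ and $\B$ have the same exponents, and $C$ maps $E^+_\A$ to $E^+_\B$. So the top space of $\A\oplus\B$ is $E^+_\A\oplus E^+_\B$, and it contains the graph $U$ of $C|_{E^+_\A}$. In case (i) the cocycle $\A\oplus\B$ has class $\beta$ and rank $2d$. Thus in both cases Theorem \ref{top} gives an H-subbundle $Z\subset\E\oplus\E'$ with $Z\cap(E^+_\A\oplus E^+_\B)=U$.

The H-subbundle $Z\cap\E$ does not contain $E^+_\A$, so it is zero by irreducibility. Hence $Z$ projects injectively to $\E'$. The projection of $Z$ to $\E$ is a non-zero H-subbundle, so it is all of $\E$. Since $\E$ and $\E'$ have the same rank, both projections are isomorphisms. Thus $Z$ is the graph of an H-conjugacy. It agrees with $C$ on $E^+_\A$ because $U\subset Z$. \qed

\subsection{Proof of Theorem \ref{fac}}
We first choose $\e$ in case (i). Suppose that $\e\le\beta\chi/4$. Multiplying a cocycle by a scalar function does not change its H-subbundles. So by Lemma \ref{unif} and Theorem \ref{holder}, all H-subbundles of $\A$ and $\B$ are $\alpha$-H\"older, where $\alpha\le\beta$ depends only on $f$ and $\beta$. Hence all factors have class $\alpha$. We take
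$$\e=\min\{\beta\chi/4,\ \alpha\chi/(2d)\}.$$
By \eqref{conf}, the extreme exponents of each factor differ by at most $\e$. Therefore, in both cases (i) and (ii), Theorem \ref{top} applies to each factor, and to the direct sum of any two factors with the same top exponent.

For a factor $\F$ we denote by $\F^\la$ its restriction to the Oseledets space of the exponent $\la$, which may be zero, and we put $\F^+=\F^{\la_+(\F)}$. We claim the following.
\begin{itemize}
\item[(a)] $\F^+$ has no proper non-zero measurable invariant subbundle.
\item[(b)] If $\F_1^+$ and $\F_2^+$ are measurably conjugate, then $\F_1$ and $\F_2$ are H-conjugate.
\end{itemize}
Claim (a) follows at once from Theorem \ref{top} and irreducibility. For (b), the top exponents are equal, and Theorem \ref{top} gives an H-subbundle $Z$ of $\F_1\oplus\F_2$ whose intersection with the top space is the graph of the given conjugacy. By irreducibility, $Z$ meets each summand trivially and projects onto each of them. So it is the graph of an H-conjugacy.

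Let $m(\F)$ be the multiplicity of the H-conjugacy class of $\F$ among the factors of $\A$ minus its multiplicity among the factors of $\B$. Suppose that $m$ is not identically zero, and let $\la$ be the largest value of $\la_+(\F)$ with $m(\F)\ne0$.

A maximal flag of H-subbundles of $\A$ cuts out a measurable invariant flag in the Oseledets space of $\la$. Its quotients are the cocycles $\F^\la$, where $\F$ runs over the factors of $\A$. The same is true for $\B$. The two Oseledets spaces are measurably conjugate, so by the measurable Jordan--H\"older theorem they have the same measurably irreducible factors.

The classes with $m(\F)=0$ contribute equally to the two sides, and those with $\la_+(\F)<\la$ contribute nothing. Each remaining class has $\F^\la=\F^+$. By (a) and (b), these cocycles $\F^+$ are measurably irreducible and pairwise non-conjugate. Hence $m(\F)=0$ for each of them, which contradicts the choice of $\la$.

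The last assertion of the theorem follows, since the exponents and the periodic eigenvalues of a cocycle are those of its factors. \qed

\subsection{Proof of Corollary \ref{const}}
We equip the constant cocycle with the identity holonomies. Its real Jordan form gives a flag of H-subbundles with conformal quotients. So by Theorem \ref{fac}, $\B$ has a H\"older invariant flag in which each quotient $\F$ satisfies $\|\F^n_x\|\le K\rho^n$ for all $n\in\Z$, where $\rho$ is the modulus of an eigenvalue of $\A$.

We show by induction along this flag that there is a H\"older invariant splitting $\E'=\bigoplus_\rho\E'_\rho$ with
$$\|\B^n_x|_{\E'_\rho}\|\le K(1+|n|)^d\rho^n\quad\text{for all }n\in\Z .$$
Indeed, suppose that one member of the flag is split in this way and the next quotient $\F$ has rate $\rho_0$. For $\rho\ne\rho_0$, the cocycle induced on the bundle of linear maps from $\F$ to the summand of rate $\rho$ is uniformly contracting or uniformly expanding. So the corresponding off-diagonal block is removed by summing a geometric series, and the sum is H\"older by $(*)$. The remaining block extends the summand of rate $\rho_0$ and increases the degree of polynomial growth by at most one.

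Each $\B|_{\E'_\rho}$ is fiber bunched, so it has holonomies. The conjugacy $C$ preserves exponents. Hence it is a direct sum of conjugacies $C_\rho$ between cocycles with the single exponent $\log\rho$. By Theorem \ref{top}, the graph of $C_\rho$ agrees almost everywhere with an H-subbundle. The two projections of this subbundle have constant rank, so they are isomorphisms everywhere. Thus each $C_\rho$, and hence $C$, agrees almost everywhere with a H\"older conjugacy. \qed

\end{document}
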